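\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
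\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Depth and twisted root numbers]{Depth and twisted root numbers for quasi-split classical groups in a small residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a symplectic or unramified even special orthogonal group over a dyadic field, the local Langlands correspondence does not preserve depth.
We compute the Moy--Prasad depth of every irreducible representation of such a group from its $L$-parameter, in terms of the root numbers of symplectic twists.
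We deduce sharp bounds for the difference of the two depths, and show that no formula in terms of Swan conductors exists.
For odd residual characteristic, the same argument shows that depth is preserved for all representations of all quasi-split classical groups.
The proof evaluates the residue of an intertwining operator by stationary phase.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\Q_p$, and $\bfH$ a quasi-split symplectic, special orthogonal or unitary group over $F$.
By the work of Arthur \cite{Ar} and Mok \cite{Mok}, the irreducible smooth representations of $H=\bfH(F)$ fall into finite $L$-packets $\Pi_\phi$.
We view the $L$-parameter $\phi$ as a linear representation through the standard representation of the dual group, and call its dimension $N$.
A representation $\pi$ has a depth, defined by the Moy--Prasad filtrations \cite{MP}, and so does $\phi$, by the upper ramification filtration.
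For general linear groups the two depths agree \cite{ABPS}.
For classical groups, Oi complemented an inequality of Ganapathy and Varma \cite{GV} as follows.

\begin{thm}[\cite{Oi}]\label{thm:Oi}
Suppose that $p>N+1$, and that $p>N+2$ if $\bfH$ is odd orthogonal. Then
\[
\max\{\depth(\pi)\mid\pi\in\Pi_\phi\}=\depth(\phi).
\]
If $\bfH$ is unitary, all members of $\Pi_\phi$ have this depth.
\end{thm}

More is known for odd $p$.
Blondel, Henniart and Stevens \cite{BHS} describe the parameters of symplectic groups on wild inertia, and Cotner and Feng \cite{CF} prove depth preservation for the Fargues--Scholze parameters of Yu's supercuspidal representations.

For $p=2$ the equality in Theorem \ref{thm:Oi} is false.
For $\Sp_2=\SL_2$, the depth of $\pi$ is the least depth of a lift of $\phi$ to $\GL_2(\C)$, which often exceeds $\depth(\phi)$ \cite{ABPS,AMPS}.
A simple supercuspidal representation of $\Sp_{2n}$ has depth $\frac1{2n}$, while its parameter has depth $\frac1{2n+1}$ \cite{HO}; the same phenomenon occurs for $\SO_{2n}$ \cite{AHKO}.
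We have found no formula in the literature, even a conjectural one, for the depth of a general representation of these groups.
The purpose of this paper is to prove one.

Let $\bfH$ be $\Sp_{2n}$ or $\SO_{2n}$, so that $\phi$ is orthogonal, and put $\phi_0=\mathbf 1^{\oplus(N-1)}\oplus\det\phi$.
For a symplectic representation $\tau$ of the Weil group $W_F$, the quotient of root numbers
\begin{equation}\label{eq:sign}
\eps(\phi,\tau):=\frac{\eps(\frac12,\phi\otimes\tau)}{\eps(\frac12,\phi_0\otimes\tau)}
\end{equation}
is a sign, independent of the additive character.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Let $p=2$, and let $\bfH$ be $\Sp_{2n}$ or a quasi-split $\SO_{2n}$ which splits over an unramified extension.
For every $L$-parameter $\phi$ and every $\pi\in\Pi_\phi$,
\[
\depth(\pi)=\max\bigl(\{\depth(\phi)\}\cup\{\depth(\tau)\mid\eps(\phi,\tau)=-1\}\bigr),
\]
where $\tau$ runs over the irreducible symplectic representations of $W_F$.
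The maximum is unchanged if we require $\dim\tau<N$.
\end{thm}

In particular the depth is constant on $L$-packets.
The formula also lets us measure how far Theorem \ref{thm:Oi} is from being true.
We normalize the valuation by $\val(F^\times)=\Z$.

\begin{thm}[Theorem \ref{thm:bound}]\label{thm:B}
In the situation of Theorem \ref{thm:A},
\[
0\le\depth(\pi)-\depth(\phi)\le\min\bigl\{\tfrac12\depth(\phi),\ \val(2)\bigr\}.
\]
For every $F$ and every $\bfH$ with $N\ge3$, each of the two upper bounds is attained by a representation of positive depth.
\end{thm}

Thus only finitely many $\tau$ have to be tested in Theorem \ref{thm:A}.
The root numbers cannot be replaced by conductors.
In Proposition \ref{prop:example} we give two parameters of $\Sp_4$ under which $W_F$ and each ramification subgroup have the same images, but whose packets have depths $\frac54$ and $\frac32$.

Our computation is uniform in $p$ and in the group, and it gives the following as well.

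\begin{thm}[Theorem \ref{thm:main}]\label{thm:C}
Let $\bfH$ be any quasi-split classical group with $p$ odd, or an unramified unitary group with $p=2$.
Then $\depth(\pi)=\depth(\phi)$ for every $\phi$ and every $\pi\in\Pi_\phi$.
\end{thm}

Let us describe the proof.
The arguments of \cite{GV,Oi} use character expansions, which are responsible for the hypothesis on $p$.
We use instead the representation of a larger classical group induced from $\tau|\det|^s\otimes\pi$.
If $\tau$ is self-dual of the sign opposite to that of $\phi$, the standard intertwining operator has a pole at $s=0$.
By the local intertwining relation, the residue is a scalar whose dependence on $\pi$ is $\eps(0,\phi\otimes\tau)^{-1}$, whether or not $\pi$ is generic.
The residue is also an explicit integral of matrix coefficients, which was studied for other purposes by Goldberg and Shahidi \cite{GS} and by Li \cite{Li}.

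We evaluate this integral by stationary phase, in the spirit of the computations of highly ramified local constants in \cite{DH,BF}.
For suitable $\tau$ of depth close to $\depth(\pi)$, it reduces to a quadratic Gauss integral attached to a minimal $K$-type of $\pi$.
Its absolute value shows that $\depth(\pi)=\depth(\phi)$ unless the endomorphism underlying the $K$-type is nilpotent.
That can happen only for $p=2$, where the $K$-type also involves a quadratic form.
We classify these nilpotent $K$-types and show that the sign of the Gauss integral detects each of them.
Their depths have even denominators, in agreement with the special role of such depths in the work of Chen, DeBacker and Tsai \cite{CDT}.

Two cases with $p=2$ are not treated here: odd orthogonal groups, and groups which split only over a ramified extension.
The method needs the self-dual norms of Section \ref{ssec:norm}, and these do not describe the filtrations of such groups in general.
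For a ramified dyadic $\SO_{2n}$, even a representation of depth zero has a parameter of positive depth \cite[Section 4.4]{Ka}.

Section \ref{sec:pre} contains the facts we need on filtrations and intertwining operators.
The stationary phase computation occupies Section \ref{sec:phase}.
Theorems \ref{thm:A} and \ref{thm:C} are proved in Section \ref{sec:depth}, and Theorem \ref{thm:B} and the example in Section \ref{sec:defect}.

\setcounter{tocdepth}{2}
\tableofcontents

\noindent{\bfseries Notation.}\quad
The ring of integers of $F$ is $\mcO$, its maximal ideal is $\mfp=\varpi\mcO$, and its residue field $\mff$ has $q$ elements.
We extend $\val$ to $\overline F$, and fix a character $\psi$ of $F$ which is trivial on $\mfp$ but not on $\mcO$.
The upper ramification subgroups of $W_F$ are $I_F^r$.

\section{Basic preliminaries}\label{sec:pre}

\subsection{Classical groups and their parameters}
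Let $E$ be the quadratic extension attached to $\bfH$ in the unitary case, and $E=F$ otherwise.
We write $x\mapsto\bar x$ for the generator of $\mathrm{Gal}(E/F)$, $A^*$ for the conjugate transpose of a matrix, and $\tr$ for the matrix trace followed by $\Tr_{E/F}$.
Put $\kappa=-1$ in the symplectic case and $\kappa=1$ otherwise.
Then $\bfH$ is the identity component of the isometry group of an $E$-vector space $W$ with a form
\[
B(x,x')=x^*Jx',\qquad J^*=\kappa J.
\]
The adjoint of $Z\in\End(W)$ is $Z^\dagger=J^{-1}Z^*J$.
The following is assumed throughout.

\begin{hyp}\label{hyp}
If $p=2$, then $\bfH$ splits over an unramified extension and is not odd orthogonal.
\end{hyp}

The depth of $\pi$ is the least $r\ge0$ such that $\pi$ has a nonzero vector fixed by some Moy--Prasad subgroup $H_{y,r+}$.
A parameter $\phi$ is a conjugate self-dual representation of $W_E\times\SL_2(\C)$ of a prescribed sign.
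For $\SO_{2n}$ the correspondence is taken up to the outer automorphism, which preserves depth.
The depth of a representation of $W_E$ is the least $r\ge0$ such that $I_F^{r+}$ acts trivially.
We identify irreducible $k$-dimensional representations of $W_E$ with supercuspidal representations of $\GL_k(E)$.
As $E/F$ is tame, this preserves depth when all filtrations are indexed by $\val$ \cite{ABPS}.

The \emph{slopes} $r_1,\dots,r_N$ of $\phi$ are the depths of the irreducible constituents of $\phi|_{W_E}$, each repeated according to its dimension. Put
\[
\sw_r(\phi)=\sum_i\max\{r_i-r,0\}.
\]
We fix an irreducible constituent $\pi_0$ of the unitary principal series induced from the trivial character.
It is tempered and has Iwahori-fixed vectors.
Its parameter $\phi_0$ is tame, and is the one in \eqref{eq:sign} for $\Sp_{2n}$ and $\SO_{2n}$.

Let $\phi$ be tempered, and let $\tau$ be irreducible and unitary, of dimension $k$ and of depth $r>0$ different from all $r_i$.
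Then $\phi\otimes\tau$ has the slopes $\max\{r_i,r\}$, each $k$ times.
Hence $L(s,\phi\otimes\tau)=1$ and
\begin{equation}\label{eq:abs}
\bigl|\eps(0,\phi\otimes\tau)/\eps(0,\phi_0\otimes\tau)\bigr|=q^{[E:F]k\sw_r(\phi)/2}.
\end{equation}
We also recall that $\eps(\frac12,V\oplus V^\vee)=\det V(-1)$.
So the sign \eqref{eq:sign} is unchanged if a summand $\rho\oplus\rho^\vee$ is added to $\phi$ or to $\tau$.

\subsection{Norms and Moy--Prasad filtrations}\label{ssec:norm}
A \emph{norm} on an $E$-vector space is a function of the form $\alpha(\sum x_ie_i)=\min_i(\val x_i+\alpha(e_i))$ for some basis $(e_i)$, which is said to split it.
Dual spaces carry the dual norms, and we regard a sesquilinear form as a map to the conjugate dual.
The \emph{level} of a linear map between normed spaces is
\[
\lev A=\min_{x\ne0}\bigl(\alpha(Ax)-\alpha(x)\bigr).
\]
The levels form a discrete set, $\lev AA'\ge\lev A+\lev A'$, and $\lev A^*=\lev A$.
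An invertible $A$ is \emph{pure} if $\lev A^{-1}=-\lev A$; multiplication by such an $A$ adds exactly $\lev A$ to all levels.
Since $E/F$ is tame,
\begin{equation}\label{eq:dual}
\psi(\tr CA)=1\text{ whenever }\lev A\ge a\quad\Longleftrightarrow\quad\lev C>-a.
\end{equation}
Put $U_u=\{1+Z\mid\lev Z\ge u\}$.
If $0<u\le t<2u$, the group $U_u/U_{t+}$ is abelian, and its characters are
\[
\psi_\Gamma(1+Z)=\psi(\tr\Gamma Z),\qquad\lev\Gamma\ge-t.
\]

\begin{defn}
A norm $\alpha$ on $W$ is \emph{admissible} if $J$ is pure of level $0$ and $J=K+\kappa K^*$ for some $K$ with $\lev K\ge0$.
For $u>0$ we put $H_{\alpha,u}=H\cap U_u$.
\end{defn}

\begin{lem}\label{lem:MP}
The filtrations $(H_{\alpha,u})_{u>0}$, for $\alpha$ admissible, are exactly the Moy--Prasad filtrations of $H$.
\end{lem}

\begin{proof}
For odd $p$ we may take $K=J/2$, and the lemma is the main result of \cite{Le}.
Let $p=2$.
By \cite{BT}, the building is the set of maximinorante norms.
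These are the norms adapted to a Witt decomposition, with opposite values on dual isotropic basis vectors and with the canonical norm on the anisotropic part.
Under Hypothesis \ref{hyp}, the anisotropic part is zero or a multiple of an unramified norm form, so these norms are admissible.
Conversely, an admissible norm is minorante, and it is maximal because it is self-dual.

By unramified descent we may compare the filtrations when $\bfH$ is split, the case of $\GL_N$ being clear.
The torus and root subgroups generating the Moy--Prasad subgroup lie in $H_{\alpha,u}$.
Conversely, let $h\in H_{\alpha,u}$, and let $e,e'$ be a hyperbolic pair in the Witt basis.
Multiplying $h$ by these generators we can arrange $he=e$ and then $he'=e'$; in the orthogonal case the last coordinate to be cleared vanishes by isotropy.
We conclude by induction on $\dim W$.
\end{proof}

\begin{lem}\label{lem:selfadj}
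If $\Gamma=\Gamma^\dagger$ and $\lev\Gamma\ge-t$ with $t>0$, then $\psi_\Gamma$ is trivial on $H_{\alpha,t}$.
\end{lem}

\begin{proof}
For $1+Z\in H_{\alpha,t}$ we have $Z+Z^\dagger=-Z^\dagger Z=-(Z_1+Z_1^\dagger)$, where $Z_1=J^{-1}Z^*KZ$.
Hence $\tr\Gamma Z=-\tr\Gamma Z_1$, and $\lev\Gamma Z_1\ge t$.
\end{proof}

\subsection{The residue of an intertwining operator}
Let $Y=E^k$, with $k$ even if $E=F$.
Consider the classical group of the space $E^k\oplus W\oplus Y$ with Gram matrix $\mathbb J$, and its elements $n(A,\delta)$ and $w$:
\[
\mathbb J=\begin{pmatrix}0&0&\kappa\\0&J&0\\1&0&0\end{pmatrix},\quad
n(A,\delta)=\begin{pmatrix}1&-A^*J&-\delta\\0&1&A\\0&0&1\end{pmatrix},\quad
w=\begin{pmatrix}0&0&-\kappa\\0&1&0\\-1&0&0\end{pmatrix}.
\]
Here $A\in\Hom(Y,W)$ and $\delta$ is a sesquilinear form on $Y$, subject to
\begin{equation}\label{eq:N}
\delta+\kappa\delta^*=A^*JA.
\end{equation}
These pairs form the unipotent radical $\mcN$ of a parabolic subgroup $P$, with
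\[
(A,\delta)(A',\delta_1)=(A+A',\ \delta+A^*JA'+\delta_1).
\]
The Levi subgroup consists of the $m(g,h)=\diag(g^{*-1},h,g)$ with $g\in\GL_k(E)$ and $h\in H$.
We write the modulus character of $P$ as $|\det g|_E^{-2\varrho}$.
Let $\Sigma=\{\sigma\mid\sigma^*=-\kappa\sigma\}$.
If $J=K+\kappa K^*$, then \eqref{eq:N} says that $\delta=\sigma+A^*KA$ with $\sigma\in\Sigma$, and $dn=dA\,d\sigma$ is a Haar measure.

If $\delta$ is invertible, a matrix multiplication gives $w\,n(A,\delta)\in\mcN\,m(\delta,h)\,\bar n$, where
\begin{equation}\label{eq:h}
C=\delta^{-1}A^*J,\qquad h=1-AC,
\end{equation}
and $\bar n$ is the element of the opposite unipotent radical with last row $(-\delta^{-1},C,1)$.
Fix norms on $Y$ and $W$.
For functions $f$ on $\GL_k(E)$ and $c$ on $H$, put
\[
\mathcal Z(s,f,c)=\int_{\lev\delta^{-1}\ge0,\ \lev C\ge0}f(\delta)\,c(h)\,|\det\delta|_E^{-s-\varrho}\,dn.
\]

We call a supercuspidal representation $\tau$ of $\GL_k(E)$ \emph{opposite} if its parameter is conjugate self-dual of the sign opposite to that of the parameters of $\bfH$.
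For $\Sp_{2n}$ and $\SO_{2n}$ this means symplectic.
For such a $\tau$ we fix $\mathcal A\ne0$ with $\mathcal A\tau(g)=\tau(g^{*-1})\mathcal A$.
We define a linear form $T_\tau$ on the span of the matrix coefficients of $\tau$ by $T_\tau(\langle\tau(\cdot)x,x^\vee\rangle)=\langle\mathcal Ax,x^\vee\rangle$.

\begin{prop}\label{prop:residue}
Let $\pi\in\Pi_\phi$ be tempered, and $c$ a matrix coefficient of $\pi$ with $c(1)=1$.
Let $\tau$ be unitary and supercuspidal, of depth $r>0$ which is not a slope of $\phi$, and let $f$ be a sum of matrix coefficients of $\tau$.
Then $\mathcal Z(s,f,c)$ converges absolutely for $\mathrm{Re}(s)\gg0$ and continues meromorphically.
If $\tau$ is not opposite, it is holomorphic at $s=0$.
If $\tau$ is opposite, then
\[
\Res_{s=0}\mathcal Z(s,f,c)=\lambda(\pi,\tau)\,T_\tau(f)
\]
for a constant $\lambda(\pi,\tau)\ne0$.
The quotient $\lambda(\pi,\tau)/\lambda(\pi_0,\tau)$ has absolute value $q^{-[E:F]k\sw_r(\phi)/2}$.
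For $\Sp_{2n}$ and $\SO_{2n}$ it is real, with sign $\eps(\phi,\tau)$.
\end{prop}

\begin{proof}
Induce $m(g,h)\mapsto|\det g|_E^{-s}\tau(g)\otimes\pi(h)$ from $P$, and let $M(s)\Phi(x)=\int_{\mcN}\Phi(wnx)\,dn$.
Take $\Phi$ supported in the open cell, equal to a fixed vector on the compact open set of those $\bar n$ whose last row has level $\ge0$, and zero on the other $\bar n$.
Then $\mathcal Z(s,f,c)$ is obtained by applying a linear form to $M(s)\Phi(1)$.

We use the following results of \cite[Proposition 2.3.1, Theorems 2.2.1 and 2.4.1]{Ar} and \cite[Proposition 3.3.1, Theorems 3.2.1 and 3.4.3]{Mok}.
(For the results on which these works rely, see \cite{AGIKMS,HD}.)
Define $M(s)$ with the standard Weyl representative, and divide it by
\[
\frac{L(s,\tau^\vee\otimes\phi)}{\eps(s,\tau^\vee\otimes\phi)L(1+s,\tau^\vee\otimes\phi)}\cdot\mathbf r(s,\tau).
\]
Here $\mathbf r(s,\tau)$ is, up to a constant, the analogous exterior square, symmetric square or Asai factor at $2s$.
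It does not depend on $\pi$; at $s=0$ it has a simple pole if $\tau$ is opposite, and no pole otherwise.
The quotient is holomorphic and unitary at $s=0$.
If $\tau$ is opposite, the Weyl element comes from the identity component of the centralizer of $\tau\oplus\phi\oplus\tau$.
The local intertwining relation then says that the quotient at $s=0$ is a multiple of $\mathcal A\otimes1$, and that for $\Sp_{2n}$ and $\SO_{2n}$ the multiple is independent of $\pi$ (compare the proof of \cite[Theorem 2.4]{At}).

The standard representative differs from $w$ by some $m(g_0,z)$ with $z$ central in $H$.
For $\Sp_{2n}$ and $\SO_{2n}$ we have $z=1$.
Indeed, the representative is a product of elements of $\GL_k(F)$ and of $k$ copies of an element acting on $W$ by an involution, and $k$ is even.
The proposition now follows from $L(s,\tau^\vee\otimes\phi)=1$ and \eqref{eq:abs}.
\end{proof}

\section{Stationary phase for the intertwining integral}\label{sec:phase}

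In this section $\pi\in\Pi_\phi$ is tempered.

\begin{defn}
A \emph{datum} for $\pi$ is a tuple $(\alpha,u,t,\Gamma)$, where $\alpha$ is an admissible norm, $0<u\le t<2u$, and $\Gamma\in\End(W)$ has level $\ge-t$, such that $\psi_\Gamma|_{H_{\alpha,u}}$ occurs in $\pi$.
We put $X=\Gamma-\Gamma^\dagger$.
\end{defn}

Fix a datum, and a matrix coefficient $c$ of $\pi$ with $c(1)=1$ which transforms by $\psi_\Gamma$ under right translation by $H_{\alpha,u}$.
Note that $(\alpha,u,t,0)$ is a datum for $\pi_0$.
Given a norm on $Y$ and $\beta\in\End(Y)$ of level $\ge-t$, we consider the condition
\begin{equation}\label{eq:S}
\lev(\beta C-CX)\le\lev C-\tfrac{t+u}2\qquad\text{for all }C\in\Hom(W,Y).
\end{equation}
For a pure $\sigma\in\Sigma$ we define the Gauss integral
\begin{equation}\label{eq:G}
\mcG_\Gamma(\sigma)=\int_{2\lev A\ge u+\lev\sigma}\psi\bigl(\tr(\beta\sigma^{-1}A^*KA-\sigma^{-1}A^*J\Gamma A)\bigr)\,dA.
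\end{equation}

\begin{prop}\label{prop:local}
Assume \eqref{eq:S}.
Let $f$ be a finite sum of supercuspidal matrix coefficients which is supported on pure forms and transforms by $\psi_\beta$ under right translation by $U_u$.
Then, for $\mathrm{Re}(s)\gg0$,
\[
\mathcal Z(s,f,c)=\int_{\sigma\in\Sigma,\ \lev\sigma\le0}f(\sigma)\,\mcG_\Gamma(\sigma)\,|\det\sigma|_E^{-s-\varrho}\,d\sigma.
\]
\end{prop}

\begin{proof}
Let $\mcN_{a,b}$ be the compact set of $(A,\delta)\in\mcN$ such that $\lev A=a$ and $\delta$ is pure of level $b$.
The function $|\det\delta|_E$ is constant on it.
The domain of integration consists of the $\mcN_{a,b}$ with $b\le0$ and $a\ge b$.

We first show that $f(\delta)c(h)$ has integral zero over $\mcN_{a,b}$ if $2a<u+b$.
Put $\mu=\frac{t+u}2$ and $a'=\mu+b-a$, so that $2a'-b>t$ and $a'>a$.
Let $\lev A'\ge a'$ and $\delta_1=A'^*KA'$.
Right translation by $(A',\delta_1)$ sends $(A,\delta)$ to $(A+A',\delta')$, where
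\[
\delta^{-1}\delta'=1+CA'+\delta^{-1}\delta_1,\qquad\lev CA'\ge\mu,\qquad\lev\delta^{-1}\delta_1>t.
\]
So it preserves $\mcN_{a,b}$, and $f(\delta')=f(\delta)\psi(\tr\beta CA')$.

Let $h'$ be attached to $(A+A',\delta')$ by \eqref{eq:h}.
We have $h^{-1}=h^\dagger=1-\kappa A\delta^{*-1}A^*J$, so \eqref{eq:N} gives
\[
h^{-1}(A+A')=A'-\kappa A\delta^{*-1}(\delta'-\delta_1).
\]
Therefore
\[
h^{-1}h'=1+\kappa A\delta^{*-1}A'^*J-(A'+\kappa A\delta^{*-1}\delta_1)\,\delta'^{-1}(A+A')^*J.
\]
This differs from $1+(A'C)^\dagger-A'C$ by terms of level at least $\min\{2\mu,2a'-b\}>t$.
Hence $h^{-1}h'\in H_{\alpha,u}$ and $c(h')=c(h)\psi(-\tr CXA')$.

Thus the translation multiplies the integrand by $\psi(\tr(\beta C-CX)A')$.
By \eqref{eq:S} we have $\lev(\beta C-CX)\le a-b-\mu=-a'$.
By \eqref{eq:dual} the multiplier is then a nontrivial character of $A'$, and averaging over $A'$ proves the vanishing.

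There remains the region $2\lev A\ge u+b$, on which $\lev A\ge b$ is automatic.
Here $\delta=\sigma(1+\sigma^{-1}A^*KA)\in\sigma U_u$.
Moreover $h$ lies in $H_{\alpha,u}$ and is congruent to $1-A\sigma^{-1}A^*J$ modulo level $2u>t$.
The integral over $A$ is therefore $f(\sigma)\mcG_\Gamma(\sigma)$.
\end{proof}

Suppose that $L=E[\beta]$ is a field with an involution which extends that of $E$ and sends $\beta$ to $-\beta\neq0$.
We write $L_0$ for the fixed field and $\omega_\beta$ for the quadratic character of $L_0^\times$ attached to $L$.
We put
\[
\Delta(\beta)=\det(1-\beta^{-1}X\mid W\otimes_EL).
\]

\begin{lem}\label{lem:Gauss}
Suppose that $L=E[\beta]$ is a field of degree $k$, that $\sigma^{-1}\beta^*\sigma=-\beta$, and that \eqref{eq:S} holds both for $X$ and for $0$.
Then $\Delta(\beta)\in L_0^\times$, $\mcG_0(\sigma)\ne0$, and
\[
\mcG_\Gamma(\sigma)=\omega_\beta(\Delta(\beta))\,|\Delta(\beta)|_L^{-1/2}\,\mcG_0(\sigma).
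\]
\end{lem}

\begin{proof}
The quadratic form in \eqref{eq:G} has polar form
\[
\langle A,A'\rangle_X=\tr\bigl((\beta C-CX)A'\bigr),\qquad C=\sigma^{-1}A^*J.
\]
By \eqref{eq:dual} and \eqref{eq:S}, every $A$ in the dual of the lattice of integration satisfies $2\lev A>t+\lev\sigma$.
So the dual lattice is contained in the lattice of integration, and the integrand is trivial on it.
It follows that the integral does not change when the lattice is enlarged.
By \cite{We}, it equals the Weil index of the quadratic form times $|\det\langle\,,\rangle_X|_F^{-1/2}$, up to a positive constant independent of $X$.

The space $\Hom(Y,W)$ is an $L$-vector space isomorphic to $W\otimes_EL$, and $\langle Ay,A'\rangle_X=\langle A,A'\bar y\rangle_X$ for $y\in L$.
Hence $\langle\,,\rangle_X$ is the trace of a hermitian form for $L/L_0$.
Since $\langle A,A'\rangle_X=\langle A,A'-XA'\beta^{-1}\rangle_0$, the determinants of the hermitian forms for $X$ and for $0$ have ratio $\Delta(\beta)$.
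Finally, the Weil index of a hermitian form of given rank is a constant times the value of $\omega_\beta$ at its determinant \cite{We}.
\end{proof}

We apply these results to the very cuspidal representations of Carayol \cite{Ca}.

\begin{defn}
Let $L=E[\beta]$ be a field with an involution as above, with ramification index $e$ over $E$, and let $-m<0$ be the normalized valuation of $\beta$ in $L$.
Fix a uniformizer $\varpi_E$ of $E$, and let $z(\beta)$ be the residue class of $\varpi_E^{-m}\beta^{-e}$.
We call $\beta$ a \emph{test element} if $m$ is prime to $e$ and $z(\beta)$ generates the residue field of $L$ over that of $E$.
\end{defn}

The numbers $-\val\beta$, for $\beta$ a test element, are dense in the positive reals.
Indeed, take $\beta^k=y\in E$, where $\bar y=(-1)^ky$ and the normalized valuation of $y$ is negative and prime to $k$.
Here we let $k$ be a power of $2$ if $E=F$, and an odd prime otherwise.

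\begin{prop}\label{prop:test}
Let $\beta$ be a test element of degree $k$ and valuation $-r$, with
\[
0\le(t-r)\dim W\le\tfrac{t-u}2.
\]
Suppose that $r$ is not a slope of $\phi$, and that none of the eigenvalues $x_j$ of $X$ has valuation $-r$.
\begin{enumerate}
\item We have $\sw_r(\phi)=\sum_j\max\{-\val x_j-r,0\}$.
\item Let $\bfH$ be $\Sp_{2n}$ or $\SO_{2n}$.
There is a nonempty set $\mcT(\beta)$ of irreducible symplectic representations of dimension $k$ and depth $r$, depending only on $\beta$, $u$ and $\kappa$, with the following property.
If $\omega_{\beta'}(\Delta(\beta'))$ has the same value for all test elements $\beta'$ of valuation $-r$ with $z(\beta')$ conjugate to $z(\beta)$, then $\eps(\phi,\tau)$ has this value for all $\tau\in\mcT(\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Y=L$ with the norm $\val$, so that the elements of $L^\times$ are pure.
We first check \eqref{eq:S}.
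Let $\chi$ be the characteristic polynomial of $X$, of degree $d=\dim W$, and let $D=\beta C-CX$.
From $\beta^jC-CX^j=\sum_{i<j}\beta^iDX^{j-1-i}$ and $\chi(X)=0$ we get $\lev\chi(\beta)C\ge\lev D-(d-1)t$.
As $\val\chi(\beta)\le-dr$, it follows that $\lev D\le\lev C-t+d(t-r)$.
This gives \eqref{eq:S}, for $X$ and equally for $0$.

Choose $y\in L^\times$ with $\bar y=-\kappa y$.
The form $\sigma_0(x,x')=\Tr_{L/E}(y\bar xx')$ is a pure element of $\Sigma$, and $\sigma_0^{-1}\beta^*\sigma_0=-\beta$.
Let $\mcF$ be the space of functions $f$ on $\GL_k(E)/\varpi^{2\Z}$ such that $g\mapsto f(\sigma_0g)$ transforms by $\psi_\beta$ under $U_u$ on both sides.
The intertwining of $\psi_\beta$ is contained in $L^\times U_{0+}$ (\cite{Ca}, \cite[(1.5.8)]{BK}).
So $\mcF$ is a finite-dimensional Hilbert space of functions supported on pure forms.
It has an orthogonal basis of functions supported on single cosets of $\varpi^{2\Z}U_u$.
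It is also the orthogonal sum of subspaces $\mcF_\tau$ spanned by matrix coefficients of the representations $\tau$ containing $\psi_\beta$; these are unitary and supercuspidal of depth $r$.
We compare the linear forms
\[
\mcR_\pi(f)=\Res_{s=0}\mathcal Z(s,f,c)
\]
and $\mcR_{\pi_0}$ on $\mcF$ using both decompositions.

Let $f$ be supported on a single coset.
If the coset misses $\Sigma$, both forms vanish on $f$ by Proposition \ref{prop:local}.
Otherwise it meets $\Sigma$ in $\varpi^{2\Z}(\sigma+\Sigma_1)$, where $\Sigma_1$ is the part of $\Sigma$ of level $\ge u+\lev\sigma$.
The function $\mcG_\Gamma$ is constant on $\sigma+\Sigma_1$, because $2u>t$.
The substitution $(A,\sigma)\mapsto(\varpi A,\varpi^2\sigma)$ preserves the phase in \eqref{eq:G} and the measure $|\det\sigma|_E^{-\varrho}dA\,d\sigma$.
Thus $\mathcal Z(s,f,c)$ is a geometric series, and $\mcR_\pi(f)$ is a positive multiple, independent of $\pi$, of
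\[
f(\sigma)\,\mcG_\Gamma(\sigma)\int_{\Sigma_1}\psi(\tr\beta\sigma^{-1}\sigma_1)\,d\sigma_1.
\]
The annihilator of $\Sigma$ is $\{Z\mid Z^*=\kappa Z\}$.
So the last integral is nonzero if and only if there is a $\beta'$ with $\lev(\beta'-\beta)>-u$ and $\sigma^{-1}\beta'^*\sigma=-\beta'$.
Such a $\beta'$ has the same leading term as $\beta$.
Hence it is a test element of degree $k$ and valuation $-r$, with $z(\beta')$ conjugate to $z(\beta)$.
Replacing $\beta$ by $\beta'$ changes neither \eqref{eq:S} nor \eqref{eq:G}, so Lemma \ref{lem:Gauss} gives
\begin{equation}\label{eq:compare}
\mcR_\pi(f)=\omega_{\beta'}(\Delta(\beta'))\,|\Delta(\beta)|_L^{-1/2}\,\mcR_{\pi_0}(f).
\end{equation}
Here we used that $\Delta(\beta')$ and $\Delta(\beta)$ both have valuation $-\sum_j\max\{-\val x_j-r,0\}$.
Taking $\sigma=\sigma_0$, we also see that $\mcR_{\pi_0}\ne0$.

By \eqref{eq:compare}, the norms of the two linear forms have ratio $|\Delta(\beta)|_L^{-1/2}$.
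By Proposition \ref{prop:residue}, applied on each $\mcF_\tau$, the same ratio is $q^{-[E:F]k\sw_r(\phi)/2}$.
This proves (1).

Let $\mcT(\beta)$ be the set of opposite $\tau$ with $T_\tau(\mcF_\tau)\ne0$; it is nonempty since $\mcR_{\pi_0}\ne0$.
Under the assumption in (2), the identity \eqref{eq:compare} holds on all of $\mcF$ with a single constant.
Restricting it to $\mcF_\tau$ and using Proposition \ref{prop:residue}, we obtain (2).
\end{proof}

\section{Evaluation of the depth in an $L$-packet}\label{sec:depth}

Until Section \ref{ssec:main}, $\pi\in\Pi_\phi$ is tempered and $t=\depth(\pi)$.

\subsection{Twists of large depth and the largest slope}

\begin{prop}\label{prop:upper}
We have $\depth(\phi)\le t$.
For $\Sp_{2n}$ and $\SO_{2n}$, we have $\eps(\phi,\tau)=1$ for every irreducible symplectic $\tau$ of depth greater than $t$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:MP} there is an $\alpha$ such that $(\alpha,r,r,0)$ is a datum for $\pi$ for all $r>t$.
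Proposition \ref{prop:test} (1) gives $\sw_r(\phi)=0$ for a dense set of such $r$, whence the first claim.

Let $\tau$ be symplectic of depth $r>t$.
By \cite[(6.2.2), (6.2.4), (8.4.1)]{BK}, $\tau$ is compactly induced from an extended maximal simple type $(\mathbf J,\Lambda)$, which is unique up to conjugacy.
The group $\mathbf J$ normalizes a unique hereditary order $\mathfrak A$, which is principal.
Give $Y$ the norm with equally spaced values attached to $\mathfrak A$.
Then $\Lambda|_{U_r}$ is a multiple of $\psi_\beta$ for a pure $\beta$ of level $-r$.

Let $V_\Lambda\subset\tau$ be the space of $\Lambda$, so that $\tau$ is the direct sum of the translates $\tau(g)V_\Lambda$, $g\in\GL_k(F)/\mathbf J$.
The subspace $\mathcal AV_\Lambda$ carries the transform of $(\mathbf J,\Lambda)$ by $g\mapsto g^{*-1}$, which is again such a type.
Hence $\mathcal AV_\Lambda=\tau(\delta_0)V_\Lambda$ for some $\delta_0$ with $\delta_0\mathfrak A\delta_0^{-1}=\mathfrak A^*$.
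Take $x\in V_\Lambda$, and a linear form $x^\vee$ with $\langle\mathcal Ax,x^\vee\rangle\ne0$ which kills all translates other than $\tau(\delta_0)V_\Lambda$.
The corresponding matrix coefficient $f$ has $T_\tau(f)\ne0$.
It is supported on $\delta_0\mathbf J$, which consists of pure forms.

Apply Proposition \ref{prop:local} with the datum $(\alpha,r,r,0)$, for which \eqref{eq:S} is clear.
It shows that $\mathcal Z(s,f,c)$ is the same for $\pi$ and for $\pi_0$.
Thus $\lambda(\pi,\tau)=\lambda(\pi_0,\tau)$ and $\eps(\phi,\tau)=1$.
\end{proof}

Now let $t>0$.
A \emph{type} of $\pi$ is a pair $(\alpha,\Gamma)$ such that $(\alpha,t,t,\Gamma)$ is a datum.
By the definition of depth, types exist, and $\psi_\Gamma$ is nontrivial on $H_{\alpha,t}$ for each of them.

\begin{prop}\label{prop:slope}
For any type of $\pi$, the multiplicity of $t$ as a slope of $\phi$ is the number of eigenvalues of $X$ of valuation $-t$.
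\end{prop}

\begin{proof}
Let $u=2t/3$.
The abelian group $H_{\alpha,u}/H_{\alpha,t+}$ has an eigenvector in the $\psi_\Gamma$-isotypic subspace of $\pi$.
So, after changing $\Gamma$ by an element of level $>-t$, we may assume that $(\alpha,u,t,\Gamma)$ is a datum.
This does not change the number of eigenvalues of valuation $-t$.
Apply Proposition \ref{prop:test} (1) with $r<t$ sufficiently close to $t$.
Since $\depth(\phi)\le t$, its two sides are $t-r$ times the two numbers in question.
\end{proof}

\subsection{Nilpotent types}
Suppose that $\depth(\phi)<t$.
Consider types together with an orthogonal decomposition $W=W'\oplus W''$ splitting $\alpha$, such that the form $\xi=J\Gamma$ vanishes when either argument lies in $W''$.
We fix such a type with $\dim W'$ minimal. Then $W'\ne0$.

The associated graded space $\gr W'$ is a free graded module over $\gr E$.
We mark leading terms with a tilde.
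Thus $\tilde B$ is a perfect pairing of degree $0$, and $\tilde X$ is an endomorphism of degree $-t$, which is nilpotent by Proposition \ref{prop:slope}.

We speak of the \emph{dyadic case} if $p=2$ and $E=F$.
In this case we have in addition the leading term $\tilde Q$ of the quadratic form
\[
Q(x)=\begin{cases}x^*Kx&\text{if }\bfH=\SO_{2n},\\ x^*\xi x&\text{if }\bfH=\Sp_{2n}.\end{cases}
\]
It has degree $0$ and polar form $\tilde B$ in the first case, and degree $-t$ and polar form $\tilde B(\cdot,\tilde X\cdot)$ in the second.
Outside the dyadic case we fix $\vartheta\in\mcO_E$ with $\vartheta+\bar\vartheta=1$.

A nonzero homogeneous $x\in\gr W'$ is \emph{null} if $\tilde Xx=0$, $\tilde B(x,x)=0$ and, in the dyadic case, $\tilde Q(x)=0$.
The next lemma uses the familiar device of moving the point in the building to improve a degenerate $K$-type.

\begin{lem}\label{lem:null}
There is no null vector.
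\end{lem}

\begin{proof}
Let $e\in W'$ lift a null vector, and choose $e'\in W'$ with $B(e,e')=1$ and $\alpha(e')=-\alpha(e)$.
By Hensel's lemma we can make $e$ isotropic without changing its leading term: add $ye'$ in the orthogonal case and $\vartheta ye'$ in the unitary case, for a suitable $y\in F$.
After rescaling $e'$ and subtracting a multiple of $e$, we may assume that $e,e'$ is a hyperbolic pair; here we use $\lev K\ge0$.
The orthogonal decomposition $W'=(Ee\oplus Ee')\oplus W_1$ then splits $\alpha$.

Since $\xi-\kappa\xi^*=JX$ and $\tilde X\tilde e=0$, the row and column of $\xi$ indexed by $e$ agree, modulo level $>-t$, with those of a $\kappa$-hermitian form on $W'$ of level $\ge-t$.
For the diagonal entry $y$, this follows from $\tilde Q(\tilde e)=0$ in the dyadic symplectic case and is automatic in the orthogonal case; otherwise replace $y$ by $y-\vartheta(y-\kappa\bar y)$.
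By Lemma \ref{lem:selfadj} we may therefore assume that this row and column vanish.

Now increase $\alpha(e)$ and decrease $\alpha(e')$ by the same small amount.
The new norm $\alpha'$ is admissible, and $H_{\alpha',t}\subset H_{\alpha,t}$ because levels are discrete.
For $\alpha'$, the row and column of $\xi$ indexed by $e'$ have level $>-t$, so they may be dropped.
We obtain a type supported on $W_1$, contrary to minimality.
\end{proof}

\begin{prop}\label{prop:nilp}
If $\depth(\phi)<t$, then we are in the dyadic case.
Moreover there is a polynomial $S(T)=\sum_{i=1}^l\mu_iT^i\in F[T]$ with the following properties.
\begin{enumerate}
\item We have $0<2l<N$ and $\val\mu_i\ge-2it$, and $\val\mu_l=-2lt$ is an odd integer.
\item Let $\beta$ be a test element of valuation $-t$, and let $\mcT(\beta)$ be defined with $u=t$.
For $\tau\in\mcT(\beta)$ we have $\eps(\phi,\tau)=(-1)^{\Tr S(\beta^{-2})}$, where $\Tr$ denotes reduction to the residue field of $F(\beta)$ followed by the trace to $\F_2$.
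\item This sign is $-1$ for some $\beta$ of degree at most $2l$.
\end{enumerate}
\end{prop}

\begin{proof}
Outside the dyadic case, a nonzero homogeneous vector in $\ker\tilde X\cap\operatorname{im}\tilde X$ would be null.
So $\tilde X=0$, and $\Gamma$ is congruent modulo level $>-t$ to the self-adjoint element $\Gamma-\vartheta X$.
Then $\psi_\Gamma$ is trivial on $H_{\alpha,t}$ by Lemma \ref{lem:selfadj}, which is absurd.
Hence we are in the dyadic case.

\emph{The structure of the type.}
Now $\gr F$ has characteristic $2$, the operator $\tilde X$ is self-adjoint, and the forms $\tilde B$ and $\tilde B(\cdot,\tilde X\cdot)$ are alternating.
Therefore $\tilde B(x,\tilde X^ix)=0$ for all $x$ and all $i\ge0$.
Let $d$ be the least integer with $\tilde X^d=0$ on $\gr W'$.
In the orthogonal case $d\ge2$, since otherwise $\xi$ would be symmetric modulo level $>-t$ and Lemma \ref{lem:selfadj} would apply.

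Choose homogeneous $x,x'$ with $\tilde B(x',\tilde X^{d-1}x)\ne0$.
Under $\tilde X$ they generate two totally isotropic submodules of rank $d$ for $\tilde B$, in perfect duality.
The first has the basis $\tilde e_i=\tilde X^{i-1}x$, $1\le i\le d$.
Let $(\tilde e'_i)$ be the dual basis of the second.
Then $\tilde X$ kills $\tilde e_d$ and $\tilde e'_1$, and $\tilde Q$ is additive on their span.

As $\mff$ is perfect, the homogeneous squares in $\gr F$ are exactly the elements of even degree.
By Lemma \ref{lem:null}, the values $\tilde Q(\tilde e_d)$ and $\tilde Q(\tilde e'_1)$ must therefore be nonzero, with degrees of different parities.
So every nonzero homogeneous element of $\gr F$ is the value of $\tilde Q$ at a homogeneous multiple of $\tilde e_d$ or $\tilde e'_1$.
If the orthogonal complement of the two submodules were nonzero, it would contain a nonzero homogeneous vector killed by $\tilde X$.
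Adding such a multiple to it if necessary, we would get a null vector.
Hence the $\tilde e_i,\tilde e'_i$ form a basis of $\gr W'$.

Lift it to a basis $e_i,e'_i$ of $W'$.
Put $a_i=Q(e_i)$ and $a'_i=Q(e'_i)$, and define
\[
S(T)=\begin{cases}\sum_{i>j}a_ia'_jT^{i-j}&\text{if }\bfH=\SO_{2n},\\[2pt]
\sum_{i\ge j}a_ia'_jT^{i-j+1}&\text{if }\bfH=\Sp_{2n}.\end{cases}
\]
Its degree $l$ is $d-1$ and $d$ respectively, and $\mu_l=a_da'_1$.
Since $\alpha(e_i)=\alpha(e_1)-(i-1)t=-\alpha(e'_i)$ and $d\le n$, we obtain (1).

\emph{The sign.}
Write $2t=m/e$ in lowest terms.
By (1), $e$ divides $l$, and both $m$ and $l/e$ are odd.
Let $\beta$ be any test element of valuation $-t$.
Then $L_0=F(\beta^2)$, and $\beta^2$ has odd normalized valuation $-m$ in $L_0$.

By Lemma \ref{lem:Gauss} with $u=t$, we have $\omega_\beta(\Delta(\beta))=\mcG_\Gamma(\sigma_0)/\mcG_0(\sigma_0)$, where $\sigma_0$ is as in the proof of Proposition \ref{prop:test}.
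These integrals depend on $K$ only modulo $(-\kappa)$-symmetric forms and level $>0$.
They depend on $\xi$ only modulo $\kappa$-symmetric forms and level $>-t$.
Let $a=\diag(a_i)$ and $a'=\diag(a'_i)$, and let $\nu$ be the nilpotent matrix with $\nu e_i=e_{i+1}$ for $i<d$.
To compute the sign we may thus assume that, on $W'$,
\[
(K,\xi)=\left(\begin{pmatrix}a&0\\1&a'\end{pmatrix},\begin{pmatrix}0&0\\\nu&0\end{pmatrix}\right)
\quad\text{or}\quad
\left(\begin{pmatrix}0&0\\1&0\end{pmatrix},\begin{pmatrix}a&0\\\nu&a'\end{pmatrix}\right)
\]
in the orthogonal and the symplectic case respectively.
Using $J=K+\kappa K^*$ and $JX=\xi-\kappa\xi^*$, we find that $J(1-\beta^{-1}X)$ is
\[
\begin{pmatrix}2a&1+\nu^*/\beta\\1-\nu/\beta&2a'\end{pmatrix}
\quad\text{or}\quad
\begin{pmatrix}-2a/\beta&-1-\nu^*/\beta\\1-\nu/\beta&-2a'/\beta\end{pmatrix}.
\]
With $\Theta=(1-\nu/\beta)^{-1}a'(1+\nu^*/\beta)^{-1}a$, this gives
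\[
\Delta(\beta)=\frac{\det(1-4\Theta)}{\det(1-4a'a)}\quad\text{or}\quad\Delta(\beta)=\det(1+4\beta^{-2}\Theta).
\]
The matrices multiplied by $4$ here have level $\ge0$, and the trace of $\Theta$ is $\sum_{i\ge j}a_ia'_j(-\beta^2)^{j-i}$.
In both cases, therefore,
\[
\Delta(\beta)\equiv1+4S(\beta^{-2})\pmod{4\mfp_{L_0}}.
\]
For $y\in\mcO_{L_0}$, the extension $L_0(\sqrt{1+4y})$ is unramified, and it is trivial exactly when $\Tr y=0$.
Since $\beta^2$ has odd valuation, the Hilbert symbol $\omega_\beta(\Delta(\beta))=(\beta^2,\Delta(\beta))_{L_0}$ equals $(-1)^{\Tr S(\beta^{-2})}$.

The term $\mu_i\beta^{-2i}$ can be a unit only if $e$ divides $i$.
So the residue class of $S(\beta^{-2})$ is $S_0(z(\beta))$, for a polynomial $S_0\in\mff[z]$ of odd degree $j=l/e$ without constant term.
In particular the sign depends only on the conjugacy class of $z(\beta)$, and (2) follows from Proposition \ref{prop:test} (2).

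\emph{Nontriviality.}
Let $\mu$ be the leading coefficient of $S_0$, and choose $\zeta\in\mff^\times$ with $\Tr_{\mff/\F_2}(\mu\zeta)=1$.
The sum of $S_0(z)$ over the $j$ distinct roots of $z^j=\zeta$ is $j\mu\zeta=\mu\zeta$.
Grouping the roots into Galois orbits, we find one with $\Tr_{\mff(z)/\F_2}S_0(z)=1$.
Lift it to a root of unity $\hat z$, and let $\beta^{2e}=\varpi^{-m}\hat z^{-1}$.
Then $\beta$ is a test element of valuation $-t$ and degree $2e[\mff(z):\mff]\le2l$, with $z(\beta)=z$.
This proves (3).
\end{proof}

\subsection{The main theorem}\label{ssec:main}

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}.
Let $\phi$ be any $L$-parameter of $\bfH$, and $\pi\in\Pi_\phi$.
\begin{enumerate}
\item If $p$ is odd or $\bfH$ is unitary, then $\depth(\pi)=\depth(\phi)$.
\item If $\bfH$ is $\Sp_{2n}$ or $\SO_{2n}$, then
\[
\depth(\pi)=\max\bigl(\{\depth(\phi)\}\cup\{\depth(\tau)\mid\eps(\phi,\tau)=-1\}\bigr),
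\]
where $\tau$ runs over all irreducible symplectic representations of $W_F$, or only over those of dimension less than $N$.
\item In case (2), if $\depth(\pi)>\depth(\phi)$, then $2l\cdot\depth(\pi)$ is an odd integer for some positive integer $l<N/2$.
If the largest slope of $\phi$ is positive and has odd multiplicity, then $\depth(\pi)>\depth(\phi)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\pi$ be tempered.
Then (1), (2) and the first claim of (3) follow from Propositions \ref{prop:upper} and \ref{prop:nilp}.
The second claim of (3) follows from Proposition \ref{prop:slope}, because the eigenvalues of $X=-X^\dagger$ come in pairs $\pm x$.

In general, $\pi$ is the Langlands quotient of a representation induced from $\pi_1\otimes\pi'$, where $\pi_1$ is a representation of a product of general linear groups and $\pi'$ is a tempered representation of a smaller classical group.
(We count the split $\SO_2$ as a general linear factor.)
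Correspondingly $\phi=\phi_1\oplus\phi'\oplus\bar\phi_1^\vee$.
By \cite[Theorem 5.2]{MP} and the case of general linear groups,
\[
\depth(\pi)=\max\{\depth(\phi_1),\depth(\pi')\}.
\]
In case (2) we also have $\eps(\phi,\tau)=\eps(\phi',\tau)$.
So the assertions for $\pi$ follow from those for $\pi'$.
\end{proof}

\section{Evaluation of the difference of depths over dyadic fields}\label{sec:defect}

In this section $p=2$, and $\bfH$ is $\Sp_{2n}$ or $\SO_{2n}$, subject to Hypothesis \ref{hyp}.

\subsection{Sharp bounds}
By \cite{DH}, $\eps(\phi,\tau)=1$ as soon as $\depth(\tau)>2\depth(\phi)$.
We find the sharp range by reducing to $\SL_2$.

For $\SL_2$, the packet $\Pi_\phi$ consists of the constituents of the restriction of the representation $\tilde\pi$ of $\GL_2(F)$ attached to a lift of $\phi$.
Their depth is the least depth of a lift \cite{ABPS}.
Indeed, $U_{r+}$ acts through the determinant on the vectors of $\tilde\pi$ fixed by $H_{\alpha,r+}$, so an eigenvector becomes fixed after a twist.

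\begin{lem}\label{lem:SL2}
Let $\bfH=\SL_2$ and $\phi=\rho\oplus\det\rho$, where $\rho$ is a two-dimensional orthogonal representation of $W_F$.
Let $r=\depth(\phi)$ and $\pi\in\Pi_\phi$.
Then $\depth(\pi)\le r+\min\{r/2,\val(2)\}$.
For some $\rho$ we have $\depth(\pi)=r+\val(2)$.
\end{lem}

\begin{proof}
If $\det\rho=1$, then $\rho=\chi\oplus\chi^{-1}$ and $\depth(\pi)=r$.
Otherwise $\rho=\Ind_M^F\chi$, where $M/F$ is the quadratic extension attached to $\det\rho$ and $\chi$ is a character of $M^\times/F^\times$.
The lifts of $\phi$ are the $\Ind_M^F\eta$ with $\eta(x/\bar x)=\chi(x)$, where the bar now denotes the conjugation of $M$.
If $M/F$ is unramified, Hilbert's Theorem 90 for the higher unit groups lets us choose $\eta$ of the same depth as $\chi$.

Let $M/F$ be ramified, with normalized valuation $v_M$ and break $b=\depth(\det\rho)\le\min\{r,2\val(2)\}$.
For $r'\ge b$, an induced character has depth $\le r'$ if and only if the character is trivial on the units $y$ with $v_M(y-1)>2r'-b$.
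Modulo $F^\times$, an element $x\notin F$ is a uniformizer or has $i=v_M(x-1)$ positive and odd.
In these two cases $v_M(x/\bar x-1)$ equals $b$ and $i+b$ respectively.
So $v_M(x/\bar x-1)>2r$ implies $\chi(x)=1$.
We may therefore choose $\eta$ trivial on all $y$ with $v_M(y-1)>2r$.
The corresponding lift has depth at most $r+b/2$, which proves the inequality.

Now take $M=F(\sqrt\varpi)$, so that $b=2\val(2)$, and take $\chi$ of odd level $i>b$.
Then $2r=i+b$, and every $\eta$ has level at least $i+b$.
Hence every lift has depth at least $r+b/2$.
\end{proof}

\begin{thm}\label{thm:bound}
For every $\phi$ and every $\pi\in\Pi_\phi$,
\[
0\le\depth(\pi)-\depth(\phi)\le\min\bigl\{\tfrac12\depth(\phi),\ \val(2)\bigr\}.
\]
If $N\ge3$, each of the two upper bounds is attained in positive depth.
\end{thm}

\begin{proof}
Put $r=\depth(\phi)$.
By Theorem \ref{thm:main}, we must show that $\eps(\phi,\tau)=1$ for every irreducible symplectic $\tau$ of depth $t>r+\min\{r/2,\val(2)\}$.
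As $\phi\otimes\tau$ has no inertia invariants, the sign depends only on $\phi|_{W_F}$.
After removing summands $\rho\oplus\rho^\vee$, we may assume that $\phi$ is a sum of irreducible orthogonal representations of $W_F$.
Its image $G$ is then finite.

We use Deligne's induction theorem \cite[Section 2]{De}.
It says that a virtual orthogonal representation of $G$ of dimension $0$ and trivial determinant is an integral combination of virtual representations
\[
V+V^\vee\qquad\text{and}\qquad\Ind_{G'}^G(\rho-1-\det\rho),
\]
where $\rho$ is a two-dimensional orthogonal representation of a subgroup $G'$.
Apply it to $\phi-\phi_0$.
Root numbers are inductive in dimension $0$, so $\eps(\phi,\tau)$ is a product of signs
\[
\eps(\rho\oplus\det\rho,\ \tau|_{W_{F'}}),
\]
where $F'$ is the fixed field of $G'$.

Let $\Psi$ be the Herbrand function of $F'/F$, so that $I_F^x\cap W_{F'}=I_{F'}^{\Psi(x)}$, and let $e$ be the ramification index.
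Since $I_F^{r+}\subset W_{F'}$, we have $\Psi(t)=\Psi(r)+e(t-r)$; also $\Psi(r)\le er$.
Thus $\rho\oplus\det\rho$ has depth at most $\Psi(r)$, while every constituent of $\tau|_{W_{F'}}$ has depth
\[
\Psi(t)>\Psi(r)+\min\{\Psi(r)/2,\ e\val(2)\}.
\]
By Lemma \ref{lem:SL2} and Theorem \ref{thm:main} for $\SL_2$ over $F'$, each of the signs above is $1$.

For $\SL_2$, the second upper bound is attained by Lemma \ref{lem:SL2}.
The first is attained by a simple supercuspidal representation, for which the two depths are $\frac12$ and $\frac13$ \cite{HO}.
Adding unramified characters of order at most $2$ to these parameters changes neither $\depth(\phi)$ nor the signs \eqref{eq:sign}.
By Theorem \ref{thm:main} we obtain examples for every $\bfH$ with $N\ge3$.
\end{proof}

\subsection{An example for $\Sp_4$}
We take $\psi(y)=(-1)^{\Tr y}$ on $\mcO$, so that $\psi(y^2)=\psi(y)$ there.
For $x\in\mff$, let $\chi_x$ be the character of $F^\times$ which is trivial on $\varpi$ and on the roots of unity of odd order, and satisfies $\chi_x(1+y\varpi)=\psi(xy)$ for $y\in\mcO$.
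For $x\ne0$ it is quadratic of depth $1$, and $\chi_x\chi_{x'}=\chi_{x+x'}$.

\begin{prop}\label{prop:example}
Let $x_1,\dots,x_4\in\mff$ be linearly independent over $\F_2$, and let $x_5$ be their sum.
The members of the packet of $\phi=\bigoplus_{i=1}^5\chi_{x_i}$ for $\Sp_4$ have depth $\frac54$ if $\sum x_i^3=0$, and depth $\frac32$ otherwise.
\end{prop}

\begin{proof}
By Theorems \ref{thm:main} (3) and \ref{thm:bound}, the depth is $\frac54$ or $\frac32$.
If it is $\frac32$, then $l=1$ in Proposition \ref{prop:nilp}.
So it is $\frac32$ if and only if $\eps(\phi,\tau)=-1$ for some $\tau\in\mcT(\sqrt\gamma)$ with $\gamma\in F$ of valuation $-3$.
We claim that for such $\tau$, and for distinct nonzero $x,x'\in\mff$, the parameter $\phi_{x,x'}=\chi_x\oplus\chi_{x'}\oplus\chi_{x+x'}$ of $\SL_2$ satisfies
\begin{equation}\label{eq:cubic}
\eps(\phi_{x,x'},\tau)=\psi\bigl(xx'(x+x')/\varpi^3\gamma\bigr).
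\end{equation}
We have $xx'(x+x')=x^3+x'^3+(x+x')^3$.
Moreover $\phi$ agrees with $\phi_{x_1,x_2}\oplus\phi_{x_3,x_4}\oplus\phi_{x_1+x_2,x_3+x_4}$ up to repeated summands.
So the claim gives $\eps(\phi,\tau)=\psi(\sum x_i^3/\varpi^3\gamma)$, which proves the proposition.

To prove \eqref{eq:cubic}, let $M$ be the quadratic extension attached to $\chi_x$.
Choose a uniformizer $\varpi_M$ of norm $\varpi$.
As the break is $1$, its trace is $b_0\varpi$ for a unit $b_0$.
For $y\in\mcO$,
\[
\chi_{x'}(\Nr(1+y\varpi_M))=\psi\bigl(x'(b_0y+y^2)\bigr)=\psi\bigl(y^2(x'^2b_0^2+x')\bigr).
\]
This is trivial for $x'=x$, so $b_0^2\equiv1/x$.

Let $\Ind_M^F\eta$ be the lift of $\phi_{x,x'}$ constructed in Lemma \ref{lem:SL2}, with $\chi=\chi_{x'}\circ\Nr$.
There is an element $\Gamma_M=b_1/\varpi\varpi_M$, with $b_1\in\mcO$, such that $\eta(1+Z)=\psi(\Tr_{M/F}\Gamma_MZ)$ for $Z\in\mfp_M^2$.
Then
\[
\eta\Bigl(\frac{1+y\varpi_M}{1+y\bar\varpi_M}\Bigr)
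=\psi\bigl(y\Tr_{M/F}\Gamma_M(\varpi_M-\bar\varpi_M)\bigr)=\psi(yb_1b_0^2)=\psi(y^2b_1^2b_0^4).
\]
Comparing the last two displays, we get $\varpi^3\Nr\Gamma_M=b_1^2\equiv xx'(x+x')$.

The representation $\tilde\pi$ of $\GL_2(F)$ attached to this lift has depth $\frac32$.
It contains a character $\psi_\Gamma$ of $U_{3/2}$ with $\Gamma$ pure of level $-\frac32$, for the norm at the midpoint of an edge.
Twisting by a tame character $\chi'$ multiplies the $\eps$-factor of $\tilde\pi$ by $\chi'(\det\Gamma)^{-1}$, and that of $\Ind_M^F\eta$ by $\chi'(\Nr\Gamma_M)^{-1}$ \cite[Sections 23 and 25]{BH}.
Hence $\det\Gamma\equiv\Nr\Gamma_M$ modulo $1+\mfp$.
Finally, $\Gamma$ defines a type of a member of the packet of $\phi_{x,x'}$.
For this type the polynomial of Proposition \ref{prop:nilp} is $S(T)=a_1a'_1T$, and $a_1a'_1\equiv\det\Gamma$ modulo $1+\mfp$.
Now \eqref{eq:cubic} follows from Proposition \ref{prop:nilp} (2).
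\end{proof}

\begin{rem}
Both cases occur if $\mff\supset\F_{16}$.
The fifth roots of unity give depth $\frac54$, and $(1,\zeta,\zeta^2,\zeta^3,\zeta^{12})$ with $\zeta^4=\zeta+1$ gives depth $\frac32$.
In both cases $W_F$ and the $I_F^r$ with $r\le1$ map onto the group of diagonal sign matrices in $\SO_5(\C)$, while $I_F^{1+}$ acts trivially.
So the slopes of the composites of $\phi$ with all algebraic representations of the dual group do not determine $\depth(\pi)$.
\end{rem}

\begin{rem}
The description by lifts, valid for $\SL_2$, does not extend to higher rank either.
Suppose that $q\ge8$, and let $\phi$ be the sum of the $\chi_x$ over the nonzero $x$ in a three-dimensional $\F_2$-subspace of $\mff$.
This parameter of $\Sp_6$ factors through $G_2(\C)$, so it has a lift of depth $1$ to $\mathrm{Spin}_7(\C)$.
Yet its packet has depth greater than $1$, by Theorem \ref{thm:main} (3).
\end{rem}

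\end{document}
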